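\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\ka}{\varkappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\Fin}{F^{\mathrm{in}}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title{GLOBAL SOLUTIONS AND THE VLASOV--MAXWELL LIMIT FOR POINT CHARGES IN BOPP--LAND\'E--THOMAS--PODOLSKY ELECTRODYNAMICS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ relativistic point charges in three dimensions, coupled to the field of Bopp--Land\'e--Thomas--Podolsky electrodynamics, self-force included. Elskens and Kiessling proposed this Lorentz-covariant model as a microscopic foundation for the relativistic Vlasov--Maxwell system, and left the rigorous derivation open. We give this derivation. The particle system and its Vlasov equation have global solutions for data of any size. For a fixed Bopp parameter $\ka$, particles with independent initial data follow the Vlasov characteristics up to an error $N^{-1/2}(\log N)^2$. Moreover, $\ka$ may tend to infinity with $N$, provided $\ka\le N^\theta$ with $\theta<1/9$. With probability tending to one, the particle dynamics is then unique, and all trajectories, as well as the microscopic field, are within $O(\ka^{-2})$ of those of a given Vlasov--Maxwell solution, on any compact time interval where the latter is smooth.
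\end{abstract}

\section{Introduction}

Consider a collisionless gas of identical charges, in units where the speed of light is one. A particle of momentum $p\in\R^3$ in a field $F=(E,B)$ has Lorentz factor, velocity and Lorentz force
\[
\gamma(p)=\sqrt{1+|p|^2},\qquad v(p)=p/\gamma(p),\qquad L(F,p)=E+v(p)\times B .
\]
Kinetic theory describes the gas by a density $f(t,x,p)$ which obeys
\begin{equation}\label{vlasov}
\partial_tf+v(p)\cdot\nabla_xf+L(F,p)\cdot\nabla_pf=0,\qquad (\rho,j)=\int(1,v(p))f\dd p ,
\end{equation}
and it determines the field from
\begin{equation}\label{maxwell}
\partial_tB+\operatorname{curl}E=0,\quad \operatorname{div}B=0,\quad
\partial_tE-\operatorname{curl}B=-j,\quad \operatorname{div}E=\rho .
\end{equation}
This is the relativistic Vlasov--Maxwell system. It is meant to approximate the motion of many point charges. Our purpose is to prove this, starting from a relativistic law of motion for such charges.

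\subsection{Discussion of the microscopic model}

The Maxwell field of a point charge is infinite at the charge, so \eqref{maxwell} and the Lorentz force do not define a particle dynamics. Two remedies are classical.
\begin{enumerate}
\item The \emph{Abraham model} spreads each charge over a rigid ball \cite{Sp}. This gives up both point particles and Lorentz covariance.
\item The theory of \emph{Bopp, Land\'e, Thomas and Podolsky} (BLTP) \cite{Bo,LT,Po} keeps both. It replaces the last two equations of \eqref{maxwell} by
\begin{equation}\label{bltp}
(1+\ka^{-2}\Box)(\partial_tE-\operatorname{curl}B)=-j,\qquad (1+\ka^{-2}\Box)\operatorname{div}E=\rho ,
\end{equation}
where $\Box=\partial_t^2-\Delta$ and $\ka$ is a large parameter.
\end{enumerate}
In BLTP theory the retarded field $K[Z]$ of a unit charge with world-line $Z=(X,P)$ is bounded, though discontinuous at the charge. It consists of a term carried by the light cone and an integral over the past; see \eqref{K}. The charge feels only the second part of its own field. This rule appears in \cite{LT,Za,GPT}, and it is derived from the conservation of energy and momentum in \cite{HR}. A force law based on momentum balance is developed in \cite{Ki}.

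\subsection{Mean-field scaling and Cauchy problem}

We give each of $N$ particles charge $1/N$ and mass $1/N$. The equations of motion are
\begin{equation}\label{Nbody}
\dot X_i=v(P_i),\qquad \dot P_i=L\big(F_N(t,X_i),P_i\big),\qquad
F_N=\Fin+\frac1N\sum_{j=1}^NK[Z_j],
\end{equation}
with $Z_i(0)=z_i$. Here $\Fin$ is a source-free Maxwell field. For $t<0$ the world-lines are continued as straight lines. Thus the initial field is the sum of $\Fin$ and of the fields of uniformly moving charges. Equation \eqref{vlasov} with the BLTP field equations, under the same convention, will be called the \emph{Vlasov--BLTP system}. We treat one species of particles, and take $\ka\ge1$.

Elskens and Kiessling \cite{EK} argued that the Vlasov--Maxwell system should follow from BLTP point charges by letting first $N\to\infty$ and then $\ka\to\infty$, provided the particle dynamics lasts long enough. They presented this as a road map and not as a proof. We establish each step:
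\begin{itemize}
\item the Vlasov--BLTP system and \eqref{Nbody} have global solutions (Theorems~\ref{th:vlasov} and~\ref{th:N});
\item the limit $N\to\infty$ holds at fixed $\ka$ (Theorem~\ref{th:mf});
\item the limit $\ka\to\infty$ holds with rate $\ka^{-2}$ (Theorem~\ref{th:kappa}).
\end{itemize}
Our main result, Theorem~\ref{th:main}, goes further: the two limits may be taken together. Let $(f^\infty,F^\infty)$ be a smooth Vlasov--Maxwell solution on $[0,T]$, with characteristics $Z^\infty(t;z)$. Draw the $z_i$ independently from its initial density. If $\ka\le N^\theta$ and $\theta<1/9$, then with probability at least $1-CN^{-2/3}$,
\[
\max_i\sup_{t\le T}|Z_i(t)-Z^\infty(t;z_i)|+\sup_{[0,T]\times\cB}|F_N-F^\infty|\le C\ka^{-2},
\]
where $\cB$ is any fixed ball.

\medbreak

Earlier derivations from deterministic classical particles use extended charges. Golse \cite{Go} adapted the method of Braun--Hepp and Dobrushin \cite{BH,Do} to a fixed smearing, and obtained a mollified Vlasov--Maxwell system. The closest result is that of Lazarovici \cite{La}, who reached the unmollified system from rigid charges of radius at least $N^{-\theta}$, $\theta<1/12$. He assumes a uniform bound on the densities of the regularised kinetic solutions, and obtains no rate for the removal of the regularisation. We need no such assumption. Our length $\ka^{-1}$ plays the role of his radius, although the models differ. For BLTP particles, local well-posedness is due to Kiessling and Tahvildar-Zadeh (see \cite{KT,Ki}), and global existence for one particle in an external force is proved in \cite{HR}. We know of no earlier global $N$-body theorem or mean-field theorem for this model.

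Our method comes from the work of Carrillo and Labrunie \cite{CL} on a one-dimensional Vlasov--Maxwell system for laser-plasma interaction. There, the Green function of the wave equation is bounded and fills the light cone. The fields then satisfy \emph{linear} estimates, which drive an iteration of Cooper--Klimas type \cite{CK}. Derivatives of the fields are controlled by dividing by the difference between the particle speed and the speed of light, a device which goes back to \cite{GSt,GSc}; see also \cite{BGP}. The three-dimensional BLTP Green function is again a bounded function on the solid cone, and the same programme applies to it, one world-line at a time.

Used alone, this programme costs a factor $\exp(C\ka^2T)$, and only allows $\ka$ of order $\sqrt{\log N}$. To reach a power of $N$, we split the field at the length scale $\ka^{-2}$. Above this scale, we perform the division in Fourier variables, where it is uniform in $\ka$. Below it, we perform the division once more in physical space, and the small scale pays for the factor $\ka^2$. The comparison with independent particles is borrowed from \cite{BP,LP}, and one-sided bounds like \eqref{K1} from \cite{HJ}. The $L^2$ control of a field by displacements is in the spirit of Loeper \cite{Lo}.

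Section~2 studies the field of one world-line. Section~3 constructs the kinetic solutions and lets $\ka\to\infty$. Section~4 treats the particle system, and Section~5 the mean-field limit. The Fourier formulae are collected in the Appendix.

\section{The field of a prescribed world-line}

Fix $T>0$. We write $\|\cdot\|_t$ for the supremum norm on $[0,t]\times\R^3$. Constants $C$ never depend on $N$ or $\ka$; a dependence on $\ka$ is shown as $C_\ka$.

\subsection{Representation of the retarded field}

\begin{definition}
A \emph{world-line} is a map $Z=(X,P):(-\infty,T]\to\R^6$ such that $P$ is Lipschitz, $P$ is constant on $(-\infty,0]$, and $\dot X=V:=v(P)$. We write $Z\in\cW_M$ if $|P|\le M$ and $|\dot P|\le M$. We set $\Gamma(t)=\max_{\tau\le t}\gamma(P(\tau))$.
\end{definition}

For $s\ge0$, let $\tau_s=\tau_s(t,x)$ be the zero of
\begin{equation}\label{psi}
\psi(\tau)=t-\tau-\sqrt{s^2+|x-X(\tau)|^2}.
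\end{equation}
It is unique, since the slope of $\psi$ lies between $-2$ and $-(1-\sup|V|)<0$. Put $R=t-\tau_s$ and $n=(x-X(\tau_s))/R$. Then $|n|\le1$, and
\begin{equation}\label{R}
R\ge\max\{s,\tfrac12|x-X(t)|\},
\end{equation}
because $|x-X(t)|\le|x-X(\tau_s)|+R\le2R$. Implicit differentiation gives, with $V=V(\tau_s)$,
\begin{equation}\label{dtau}
\partial_t\tau_s=\frac1{1-n\cdot V},\qquad \nabla_x\tau_s=\frac{-n}{1-n\cdot V},\qquad
\partial_s\tau_s=\frac{-s}{R(1-n\cdot V)} .
\end{equation}

The retarded fundamental solution of $(1+\ka^{-2}\Box)\Box$ is the difference of those of $\Box$ and $\Box+\ka^2$. It equals
\[
\frac1{4\pi}\,g\big(\sqrt{t^2-|x|^2}\big)\,\mathbf 1_{|x|<t},\qquad g(s)=\frac{\ka J_1(\ka s)}{s},
\]
where $J_k$ is the Bessel function; see \cite[Section~2]{HR}. The potentials of $Z$ are therefore $(4\pi)^{-1}\int_{-\infty}^{\tau_0}g(s)(1,V)\dd\tau$, where $s$ is the Minkowski distance from $(\tau,X(\tau))$ to $(t,x)$. We differentiate, and take $s$ as the variable of integration, as in \cite{GPT}. Since $g(0)=\ka^2/2$ and $g'(s)=-\ka^2J_2(\ka s)/s$, the field is
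\begin{equation}\label{K}
K[Z](t,x)=\ka^2\int_{[0,\infty)}\Omega\big(n,V(\tau_s)\big)\,\nu(\mathrm ds),
\end{equation}
where
\[
\Omega(n,V)=\frac{(n-V,\;V\times n)}{1-n\cdot V},\qquad
\nu(\mathrm ds)=\frac1{4\pi}\Big(\frac12\,\delta_0(\mathrm ds)-\frac{J_2(\ka s)}{s}\dd s\Big).
\]
The total variation $\|\nu\|$ is finite and independent of $\ka$. At $x=X(t)$ we define $K[Z]$ by omitting the atom of $\nu$. This is the self-field of \cite[Theorem~1]{HR}.

\subsection{\emph{A priori} estimates}

The first estimate is linear in the energy, and does not involve the acceleration.

\begin{lemma}\label{lem:size}
With $C_0=3\|\nu\|$, one has $|K[Z](t,x)|\le C_0\ka^2\Gamma(t)$ everywhere.
\end{lemma}
\begin{proof}
We have $|V\times n|=|V\times(n-V)|\le|n-V|$ and $|n-V|^2\le2(1-n\cdot V)$. Hence $|\Omega|^2\le4/(1-|V|)\le8\gamma^2$.
\end{proof}

In the rest of this section $\bar Z\in\cW_M$, constants depend on $M$, and
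\[
r=\min\{1,|x-\bar X(t)|\}.
\]
Bars denote quantities attached to $\bar Z$. The function $\Omega(n,v(p))$ is smooth on $\{|n|\le1,\ |p|\le M\}$.

\begin{lemma}\label{lem:decay}
One has $|K[\bar Z](t,x)|\le C\ka^{1/2}r^{-3/2}$.
\end{lemma}
\begin{proof}
An integration by parts in \eqref{K} gives $4\pi K=-\int_0^\infty g(s)\,\partial_s\Omega\dd s$. By \eqref{dtau}, $|\partial_s\Omega|\le C(s/\bar R)(1+1/\bar R)$. Moreover $|g(s)|\le C\ka^{1/2}s^{-3/2}$, and $\bar R\ge(s+r)/3$ by \eqref{R}. Thus
\[
|K|\le C\ka^{1/2}\int_0^\infty s^{-1/2}\big((s+r)^{-2}+(s+r)^{-1}\big)\dd s\le C\ka^{1/2}r^{-3/2}.\qedhere
\]
\end{proof}

Now let $Z$ be a second world-line, with $|P|\le M$ and $Z=\bar Z$ for $t\le0$. We set
\[
d^X(t)=\max_{\tau\le t}|X-\bar X|,\qquad d^P(t)=\max_{\tau\le t}|P-\bar P|,\qquad d=d^X+d^P .
\]

\begin{lemma}\label{lem:lip}
For $r>0$ and any $(t',x')$,
\begin{equation}\label{K1}
|K[Z](t',x')-K[\bar Z](t,x)|\le C\ka^2\Big(\frac{d^X(t')+|t'-t|+|x'-x|}{r}+d^P(t')\Big).
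\end{equation}
The self-fields satisfy
\begin{equation}\label{Kself}
|K[Z](t,X(t))-K[\bar Z](t,\bar X(t))|\le C_\ka\,d(t).
\end{equation}
\end{lemma}
\begin{proof}
Let $\delta$ be the numerator in \eqref{K1}. Let $\tau_s,R,n$ refer to $Z$ and the point $(t',x')$. The two functions \eqref{psi} differ by at most $\delta$ at $\tau_s$, so $|\tau_s-\bar\tau_s|\le C\delta$. Hence $|R-\bar R|+|Rn-\bar R\bar n|\le C\delta$. From the identity $\bar R(n-\bar n)=(Rn-\bar R\bar n)+(\bar R-R)n$ we get
\begin{equation}\label{diff}
|n-\bar n|\le C\delta/\bar R,\qquad |P(\tau_s)-\bar P(\bar\tau_s)|\le d^P(t')+C\delta .
\end{equation}
Since $\bar R\ge r/2$, this proves \eqref{K1} when $x'\ne X(t')$. If $x'=X(t')$, then $r\le\delta$ and Lemma~\ref{lem:size} suffices. For \eqref{Kself}, use $\bar R\ge s$ in \eqref{diff}, and note that $\int_0^\infty s^{-2}|J_2(\ka s)|\dd s<\infty$.
\end{proof}

The next lemma shows that the difference of two fields has one more derivative, at the price of a difference of accelerations. We fix a Borel representative of $\dot P$ which vanishes for $t\le0$.

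\begin{lemma}\label{lem:second}
Assume also that $Z\in\cW_M$ and that $\dot{\bar P}$ is $M$-Lipschitz on $(0,T]$. Put $\delta K=K[Z]-K[\bar Z]$ and $a=|\dot P-\dot{\bar P}|$. If $|x-\bar X(t)|\ge4\max\{d(t),|y|\}$ and $r>0$, then
\begin{multline}\label{K2}
|\delta K(t,x)-\delta K(t,x-y)|\\
\le C\ka^2|y|\Big(\frac{d(t)}{r^2}+\int_0^1\!\!\int a\big(\tau_s(t,x-\lambda y)\big)\,|\nu|(\mathrm ds)\dd\lambda\Big).
\end{multline}
\end{lemma}
\begin{proof}
On the segment from $x$ to $x-y$ we have $R,\bar R\ge r/4$. Fix $s$. By \eqref{dtau} and the chain rule, the derivative of $\Omega(n,V(\tau_s))$ along the segment is, for almost every $\lambda$, the product of $y$ with
\[
\frac{\alpha(n,P(\tau_s))}{R}+\beta(n,P(\tau_s))\,\dot P(\tau_s),
\]
where $\alpha$ and $\beta$ are smooth tensors. We subtract the same expression for $\bar Z$. By \eqref{diff}, the arguments of $\alpha$ and $\beta$ change by at most $Cd/r$. Also $|1/R-1/\bar R|\le Cd/r^2$.

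It remains to compare the accelerations. The two functions \eqref{psi} coincide for $\tau\le0$. So $\tau_s$ and $\bar\tau_s$ are either equal or both positive. In both cases
\[
|\dot P(\tau_s)-\dot{\bar P}(\bar\tau_s)|\le a(\tau_s)+M|\tau_s-\bar\tau_s|\le a(\tau_s)+Cd .
\]
Integration in $\lambda$ and $s$ gives \eqref{K2}.
\end{proof}

\section{Iterative procedure and global kinetic solutions}

The following assumption is in force from now on.

\begin{hypothesis}\label{H1}
The function $f_0$ is a bounded probability density on $\R^6$ with compact support. The source-free field $\Fin$ is bounded and Lipschitz on $[0,T]\times\R^3$ for every $T$.
\end{hypothesis}

\subsection{The recurrence operator and its fixed point}

Let $F$ be bounded and Lipschitz. Let $Z(t;z)$ be the characteristic of \eqref{vlasov} with $Z(0;z)=z$, continued as a straight line for $t<0$. The flow preserves volume, and $f(t,Z(t;z))=f_0(z)$ defines the solution of \eqref{vlasov}. We set
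\[
\cL F=\Fin+\int K[Z(\cdot\,;z)]\,f_0(z)\dd z .
\]
By superposition, $\cL F$ solves the BLTP equations with the sources of $f$. A fixed point of $\cL$, with its density, is called a \emph{characteristic solution} of the Vlasov--BLTP system.

\begin{theorem}\label{th:vlasov}
For every $T$ and $\ka$ there is a unique characteristic solution $(f^\ka,F^\ka)$ on $[0,T]$. The iterates of $\cL$ converge uniformly to $F^\ka$ from any bounded Lipschitz field. The norm of $F^\ka$ in $W^{1,\infty}([0,T]\times\R^3)$ is bounded uniformly for $\ka$ in bounded sets.
\end{theorem}
\begin{proof}
Along characteristics, $|\mathrm d\gamma/\mathrm dt|\le|F|$. Lemma~\ref{lem:size} thus gives
\[
\|\cL F\|_t\le A_0+C_0\ka^2\int_0^t\|F\|_\tau\dd\tau,\qquad A_0=\|\Fin\|_T+C_0\ka^2\max_{\operatorname{supp}f_0}\gamma .
\]
For any $A\ge A_0$, the condition $\|F\|_t\le A\exp(C_0\ka^2t)$ on $[0,T]$ is therefore preserved by $\cL$. Under this condition, the characteristics issued from $\operatorname{supp}f_0$ lie in a fixed class $\cW_M$, and $\rho\le CM^3\|f_0\|_\infty$. Consequently
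\begin{equation}\label{invr}
\int\frac{f_0(z)\dd z}{\min\{1,|x-X(t;z)|\}}\le1+\int_{|y-x|\le1}\frac{\rho(t,y)}{|x-y|}\dd y\le C_\ka .
\end{equation}
By \eqref{K1} with $Z=\bar Z$, the field $\cL F$ has a Lipschitz constant which does not depend on that of $F$. Hence all iterates are uniformly Lipschitz.

For two fields with these bounds, Gronwall's lemma gives $d(t)\le C_\ka\int_0^t\|F_1-F_2\|_\tau\dd\tau$ for the characteristics issued from one point. Then \eqref{K1} and \eqref{invr} yield
\[
\|\cL F_1-\cL F_2\|_t\le C_\ka\int_0^t\|F_1-F_2\|_\tau\dd\tau .
\]
The differences of successive iterates are thus $O((C_\ka T)^k/k!)$. Their limit is a Lipschitz fixed point, and the last inequality also proves uniqueness. All the constants can be taken increasing in $\ka$.
\end{proof}

\subsection{The limit $\ka\to\infty$}

We write $K=U_0-U_\ka$, where $U_0$ is the retarded Maxwell field and $U_\ka$ its analogue for $\Box+\ka^2$; see the Appendix.

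\begin{hypothesis}\label{H2}
The Vlasov--Maxwell system has a solution $(f^\infty,F^\infty)$ on $[0,T]$ with $f^\infty(0)=f_0$. The density is smooth and compactly supported, and the field is smooth with all derivatives bounded. The field $\Fin$ is the source-free Maxwell field for which
\begin{equation}\label{Finfty}
F^\infty=\Fin+\int U_0[Z^\infty(\cdot\,;z)]f_0(z)\dd z
\end{equation}
holds at $t=0$.
\end{hypothesis}

The last sentence is only a definition of $\Fin$. Indeed, at $t=0$ the integral is a superposition of boosted Coulomb fields. It has bounded derivatives of all orders and satisfies the same divergence constraints as $F^\infty(0)$. By uniqueness for Maxwell's equations, \eqref{Finfty} then holds on $[0,T]$.

Smooth solutions exist locally in time and persist while the momenta stay bounded \cite{GSt}. The recent preprint \cite{OA} states that they are global when $f_0$ is smooth and compactly supported, and the initial field has finite energy and bounded derivatives. For such data, it makes $T$ arbitrary in Hypothesis~\ref{H2}. Our proofs do not use it.

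\begin{theorem}\label{th:kappa}
Under Hypothesis~\ref{H2}, for all $\ka\ge1$,
\[
\|F^\ka-F^\infty\|_T\le C\ka^{-2},\qquad \|F^\ka\|_{W^{1,\infty}([0,T]\times\R^3)}\le C .
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{th:vlasov} we may assume that $\ka$ is large. Let $\Pi=\int U_\ka[Z^\infty]f_0\dd z$. We use \eqref{A3} with $\mu=\ka$, so that $\omega\ge\ka$. The first term contains the factor $b_++b_-=O(|\xi|\omega^{-2})$. In the second, $\nabla_pb_\pm=O(\omega^{-1})$, and an integration by parts in $\tau$ gains another factor $\omega^{-1}$. As $f^\infty$ and $L(F^\infty,p)f^\infty$ are smooth and compactly supported,
\[
\sup_{t\le T}\|\Pi(t)\|_{H^m}\le C_m\ka^{-2}\qquad\text{for every }m .
\]

Set $F^{(0)}=F^\infty$ and $F^{(k+1)}=\cL F^{(k)}$. Let $Z^{(k)}$ and $f^{(k)}$ be the characteristics and density given by $F^{(k)}$. By \eqref{Finfty},
\begin{equation}\label{iter}
F^{(k+1)}-F^\infty=-\Pi+\int\big(K[Z^{(k)}]-K[Z^\infty]\big)f_0\dd z .
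\end{equation}
By induction and \eqref{A1}, these differences belong to every $H^m(\R^3)$, and $f^{(k)}$ is smooth in $(x,p)$.

Put $u_k(t)=\|F^{(k)}(t)-F^\infty(t)\|_{H^3}$, and suppose that $u_k\le1$ on $[0,T]$. Then $F^{(k)}$ and $\nabla_xF^{(k)}$ are bounded by a constant, and $w=f^{(k)}-f^\infty$ is supported in a fixed compact set. It solves
\[
\partial_tw+v\cdot\nabla_xw+L(F^{(k)},p)\cdot\nabla_pw=-L(F^{(k)}-F^\infty,p)\cdot\nabla_pf^\infty,\qquad w(0)=0 .
\]
The transport field is divergence free. In the $H^3(\R^6)$ energy estimate, the commutators with one, two or three $x$-derivatives on $F^{(k)}-F^\infty$ are bounded in $L^2_x$ by products of type $L^\infty\cdot L^2$, $L^4\cdot L^4$ and $L^2\cdot L^\infty$. The Sobolev embeddings in $\R^3$ then give $\|w(t)\|_{H^3}\le C\int_0^tu_k$.

By \eqref{A1}, the $H^3$ norm of the integral in \eqref{iter} is at most $C\int_0^t\|w\|_{H^3}$. Hence
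\[
u_{k+1}(t)\le C\ka^{-2}+C\int_0^tu_k(\tau)\dd\tau .
\]
Since $u_0=0$, induction gives $u_k(t)\le C\ka^{-2}\e^{Ct}\le1$ for all $k$, once $\ka$ is large.

Finally, differentiate \eqref{A3} in $t$, for $\mu=0$ and $\mu=\ka$. The result consists of multipliers of size $O(1+|\xi|^{-1})$ applied to $\partial_tf^{(k)}$ and $L(F^{(k)},p)f^{(k)}$. These functions are bounded in $H^2$ and have a fixed compact support, and $|\xi|^{-1}$ is locally square integrable. So $\partial_t(F^{(k+1)}-\Fin)$ is bounded in $H^2\subset L^\infty$, uniformly in $k$ and $\ka$. We conclude by letting $k\to\infty$.
\end{proof}

\section{Global solutions for $N$ point charges}

We say that two particles \emph{collide} when $X_i=X_j$, and \emph{coincide} when $Z_i=Z_j$. The force is discontinuous at collisions, so we allow any value of the natural size there. Proposition~\ref{pr:unique} will show that this freedom plays no role for typical data.

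\begin{definition}\label{def:sol}
World-lines $Z_1,\dots,Z_N$ form a \emph{solution} of \eqref{Nbody} if $Z_i(0)=z_i$ and, for almost every $t>0$,
\[
\dot P_i=L\Big(\Fin(t,X_i)+\frac1N\sum_jK_{ij}(t),\,P_i\Big).
\]
Here $K_{ij}(t)=K[Z_j](t,X_i(t))$, except when $i\neq j$ and $X_i(t)=X_j(t)$. In that case we only require $|K_{ij}(t)|\le C_0\ka^2\Gamma_j(t)$.
\end{definition}

\begin{theorem}\label{th:N}
For all $N$, $\ka$ and $z_1,\dots,z_N$, there is a solution defined for all $t\ge0$. Every solution satisfies
\begin{equation}\label{energy}
\frac1N\sum_i\Gamma_i(t)\le\Big(\frac1N\sum_i\Gamma_i(0)+t\|\Fin\|_t\Big)\e^{C_0\ka^2t}.
\end{equation}
If a solution has no coincidence in $[0,T]$, then it is the only solution on $[0,T]$, and it has finitely many collision times there.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:size},
\[
\Gamma_i(t)\le\Gamma_i(0)+t\|\Fin\|_t+C_0\ka^2\int_0^t\frac1N\sum_j\Gamma_j(\tau)\dd\tau .
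\]
Averaging over $i$ gives \eqref{energy}. This in turn bounds every $P_i$ and $\dot P_i$ on bounded time intervals.

For existence, let $h>0$. Evaluate the integrand of \eqref{K} at $s+h$ instead of $s$, still omitting the atom in the self-field. Now $R\ge h$. So the modified fields at time $t$ depend only on the world-lines before $t-h$, and they are Lipschitz in $x$. The modified system is solved successively on intervals of length $h$, and obeys the same bounds.

Along a sequence $h\to0$, the world-lines converge locally uniformly, and the functions $K^h_{ij}$ converge weakly-$*$ in $L^\infty_{\rm loc}$. The limits satisfy $|K_{ij}|\le C_0\ka^2\Gamma_j$. If $i=j$ or $X_i(t)\ne X_j(t)$, then $K^h_{ij}(t)\to K[Z_j](t,X_i(t))$, by the continuity of $\tau_s$ and dominated convergence. The limit is therefore a solution.

Suppose there is no coincidence at time $t_0$. Each pair then has distinct positions or distinct velocities, so $|X_i(t)-X_j(t)|\ge c|t-t_0|$ near $t_0$, for some $c>0$. Thus collision times are isolated. If two solutions agree up to $t_0$, the distances between them satisfy $d_i^X(t)\le(t-t_0)d_i^P(t)$. By \eqref{K1} and \eqref{Kself}, their forces differ by at most a constant times $\max_jd_j^P(t)$, for $t>t_0$ close to $t_0$. By Gronwall's lemma they agree beyond $t_0$, which proves uniqueness.
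\end{proof}

\section{The mean-field limit}

Fix $\theta\in(0,1/9)$ and $\Lambda>0$. Fix also a ball $\cB\subset\R^3$ containing all points within distance $T$ of the spatial support of $f_0$. Throughout this section we assume
\begin{equation}\label{regime}
1\le\ka\le N^\theta,\qquad \|F^\ka\|_{W^{1,\infty}([0,T]\times\R^3)}\le\Lambda .
\end{equation}
The second condition holds for fixed $\ka$ by Theorem~\ref{th:vlasov}, and uniformly in $\ka$ under Hypothesis~\ref{H2}. Constants depend only on $\theta,\Lambda,T,\cB$ and the data, and $N$ is large in terms of these.

The $z_i$ are independent with law $f_0$. Let $\bar Z_i$ be the characteristic of $F^\ka$ issued from $z_i$. By \eqref{regime}, there is an $M$ such that $\bar Z_i\in\cW_M$, $\dot{\bar P}_i$ is $M$-Lipschitz on $(0,T]$, and $\bar X_i(t)$ has a density bounded by $M$. We put
\[
\bar F_N=\Fin+\frac1N\sum_jK[\bar Z_j],\qquad r_j(t,x)=\min\{1,|x-\bar X_j(t)|\},
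\]
and we introduce three small quantities:
\[
S=\sqrt{\ka/N}\,(\log N)^2,\qquad \ell=N^{-1/4},\qquad \ep=\ep_0\ka^{-2}.
\]
The constant $\ep_0\le1/4$ will be chosen below. Since $\theta<1/9$, for large $N$
\begin{equation}\label{scales}
\ell\le\ep,\qquad \ka^2\ell^3\le S,\qquad\text{and}\qquad \ka^4S\le N^{9\theta/2-1/2}(\log N)^2\to0 .
\end{equation}

\subsection{Estimates for independent particles}

\begin{lemma}\label{lem:good}
There is an event $\mathcal E$, of probability at least $1-\exp(-(\log N)^2)$, on which the following bounds hold for all $t\in[0,T]$:
\begin{align}
\#\{j:|x-\bar X_j(t)|\le h\}&\le CNh^3&&(x\in\R^3,\ h\ge\ell),\label{count}\\
\frac1N\sum_{j:\ \ell\le r_j\le h}r_j(t,x)^{-2}&\le Ch&&(x\in\R^3,\ \ell\le h\le1),\label{sum}\\
|\bar F_N-F^\ka|(t,x)&\le CS&&(x\in\cB).\label{lln}
\end{align}
\end{lemma}
\begin{proof}
At a fixed time, the number of $\bar X_j$ in a fixed ball of radius $4\ell$ is binomial, with mean at most $CN\ell^3=CN^{1/4}$. By Chernoff's inequality, it exceeds twice this bound with probability at most $\exp(-cN^{1/4})$. Take a union bound over an $\ell$-net of $[0,T]\times\cB$. As speeds are less than one, this gives \eqref{count} for $h=\ell$. Larger balls are covered by $C(h/\ell)^3$ balls of radius $\ell$. A dyadic decomposition then gives \eqref{sum}.

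For fixed $(t,x)$, the variables $K[\bar Z_j](t,x)$ are independent, with mean $F^\ka-\Fin$, and are bounded by $C\ka^2$. By Lemma~\ref{lem:decay}, their second moment is at most
\[
C\ka+C\int_{|y|\le1}\min\{\ka^4,\ka|y|^{-3}\}\dd y\le C\ka\log N .
\]
Bernstein's inequality bounds the probability that $|\bar F_N-F^\ka|(t,x)>S$ by
\[
C\exp\Big(-\frac{cNS^2}{\ka\log N+\ka^2S}\Big)\le C\exp\big(-c(\log N)^3\big).
\]
We take a union bound over an $N^{-1}$-net of $[0,T]\times\cB$. To pass from a net point to a neighbouring point, use \eqref{K1} and \eqref{sum} for the indices with $r_j\ge\ell$, and Lemma~\ref{lem:size} and \eqref{count} for the others. The field $\bar F_N$ changes by at most $C\ka^2(N^{-1}+\ell^3)\le CS$. Since $F^\ka$ is Lipschitz, \eqref{lln} follows.
\end{proof}

\subsection{Stability estimates uniform in $\ka$}

We work on $\mathcal E$, and let $(Z_i)$ be any solution of \eqref{Nbody}. Let $d_i$ be the distance $d$ of Section~2 between $Z_i$ and $\bar Z_i$, and let $a_i=|\dot P_i-\dot{\bar P}_i|$. We write
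\[
|u|_N^2=\frac1N\sum_i|u_i|^2,\qquad \cD(t)^2=\int_0^t|a(\tau)|_N^2\dd\tau .
\]
Since $d_i(t)\le(1+T)\int_0^ta_i$, we have $|d(t)|_N\le C\cD(t)$.

Let $T'\le T$ be the largest time such that $\max_id_i(T')\le\ep$. In this subsection $t\le T'$, so that $|P_i|\le M+1$. The constants do not depend on $\ep_0$. Set
\[
\delta K_j=K[Z_j]-K[\bar Z_j],\qquad G=F_N-\bar F_N=\frac1N\sum_j\delta K_j .
\]
By Lemma~\ref{lem:size} and \eqref{K1},
\begin{equation}\label{dK}
|\delta K_j(t,x)|\le C\ka^2\min\{1,\,d_j/r_j\}\quad(r_j>0),\qquad |\delta K_j(t,x)|\le C\ka^2\quad(r_j=0).
\end{equation}
At the point $x=X_i(t)$, we always read $K[Z_j]$ as the value $K_{ij}$ of Definition~\ref{def:sol}. Then \eqref{dK} remains true, because $r_j\le d_j$ at a collision. From \eqref{count}, \eqref{sum} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Gsup}
|G(t,x)|\le C\ka^2\big(\ell^3+|d(t)|_N\big)\le C\big(S+\ka^2|d(t)|_N\big).
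\end{equation}
Now write $F_N=F^\ka+(\bar F_N-F^\ka)+G$. As $X_i(t)\in\cB$, the bounds \eqref{regime} and \eqref{lln} give
\begin{equation}\label{ai}
a_i(t)\le C\big(d_i(t)+S+|G(t,X_i(t))|\big).
\end{equation}
In particular $a_i\le C$, since $\ka^2\ep\le1$. After enlarging $M$, all $Z_i$ belong to $\cW_M$ up to time $T'$.

We must remove the factor $\ka^2$ from \eqref{Gsup}, in mean square over the particles. Let $\varphi$ be a smooth probability density supported in $\{|x|\le1/2\}$. Put $\varphi_\ep=\ep^{-3}\varphi(\cdot/\ep)$ and $\eta=\varphi_\ep*\varphi_\ep$. We split
\[
G(t,X_i(t))=G_i^\flat(t)+G_i^\sharp(t),\qquad G_i^\flat(t)=(\eta*G)(t,X_i(t)).
\]

\begin{lemma}\label{lem:low}
One has $|G^\flat(t)|_N\le C\cD(t)$.
\end{lemma}
\begin{proof}
Let $Y_j$ be points with $|Y_j-\bar X_j(\tau)|\le\ep$ for some $\tau$. By \eqref{count}, $N^{-1}\sum_j\varphi_\ep(\pm(y-Y_j))\le C$ for all $y$. The Cauchy--Schwarz inequality then gives
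\begin{equation}\label{sieve}
\Big\|\frac1N\sum_ju_j\varphi_\ep(\cdot-Y_j)\Big\|_{L^2}\le C|u|_N,\qquad
\big|\big((\varphi_\ep*w)(Y_j)\big)_j\big|_N\le C\|w\|_{L^2}.
\end{equation}
By the second inequality, it suffices to show that $\|\varphi_\ep*G(t)\|_{L^2}\le C\cD(t)$.

Let $\sigma(\xi,p)$ satisfy $|\partial_p^\alpha\sigma|\le C_\alpha(1+|\xi|^{-1})$ for $|p|\le M+1$. We claim that, if $|Q_j|\le M$,
\begin{equation}\label{symbol}
\Big\|\widehat{\varphi_\ep}(\xi)\,\frac1N\sum_j\sigma(\xi,Q_j)\,u_j\,\e^{-i\xi\cdot Y_j}\Big\|_{L^2_\xi}\le C|u|_N .
\end{equation}
On $|\xi|\le1$ this holds because $|\xi|^{-1}$ is square integrable there. On $|\xi|\ge1$, cut $\sigma$ off smoothly outside $|p|\le M$, and expand it in a Fourier series in $p$. The coefficients satisfy $|\sigma_k(\xi)|\le C(1+|k|)^{-4}$, $k\in\mathbb Z^3$. Each mode only multiplies $u_j$ by a number of modulus one. So Plancherel's theorem and \eqref{sieve} prove the claim.

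Now express $\widehat G$ by \eqref{A2}, for $\mu=0$ and $\mu=\ka$. Put $Z_j^\lambda=\bar Z_j+\lambda(Z_j-\bar Z_j)$, $\delta X_j=X_j-\bar X_j$ and $\delta P_j=P_j-\bar P_j$. The difference of the right-hand sides of \eqref{A2} is the integral over $\lambda\in[0,1]$ of their $\lambda$-derivative. Omitting the index $j$, and with $b=b_\pm(\xi,P^\lambda)$, this derivative consists of
\[
\big(\delta P\cdot\nabla_pb-i(\xi\cdot\delta X)\,b\big)\,\e^{-i\xi\cdot X^\lambda}\quad\text{at time }t,
\]
and of the integral over $\tau\in[0,t]$ of $-\e^{\pm i(t-\tau)\omega}$ times
\[
\big(\delta\dot P\cdot\nabla_pb+\nabla_p^2b(\delta P,\dot P^\lambda)-i(\xi\cdot\delta X)\,\dot P^\lambda\cdot\nabla_pb\big)\,\e^{-i\xi\cdot X^\lambda}.
\]
By \eqref{cb}, each component has the form treated in \eqref{symbol}, with constants independent of $\mu$. In the first expression $|u_j|\le Cd_j(t)$, and in the second $|u_j|\le C(a_j(\tau)+d_j(t))$. Therefore
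\[
\|\varphi_\ep*G(t)\|_{L^2}\le C|d(t)|_N+C\int_0^t|a(\tau)|_N\dd\tau\le C\cD(t).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:high}
One has $\displaystyle\int_0^t|G^\sharp(t')|_N^2\dd t'\le CS^2+C\ep_0^2\,\cD(t)^2$.
\end{lemma}
\begin{proof}
With $r_{ij}=r_j(t,X_i(t))$, we split the sum
\[
G_i^\sharp=\frac1N\sum_j\int\eta(y)\big(\delta K_j(t,X_i)-\delta K_j(t,X_i-y)\big)\dd y
\]
into near pairs, $r_{ij}<4\ep$, and far pairs, $r_{ij}\ge4\ep$. The term $j=i$ and all colliding pairs are near.

\emph{Near pairs.} Since $\eta\le C\ep^{-3}$, \eqref{dK} gives $\eta*|\delta K_j|\le C\ka^2\min\{1,d_j/\ep\}$. So the $j$-th term is at most $C\ka^2$, and also at most $C\ka^2d_j/r_{ij}$. By \eqref{count}, \eqref{sum} and the Cauchy--Schwarz inequality, the near pairs contribute at most
\[
C\ka^2\ell^3+C\ka^2\ep^{1/2}\Big(\frac1N\sum_{j:\ r_{ij}<4\ep}d_j^2\Big)^{1/2}.
\]
For a given $j$, at most $CN\ep^3$ indices $i$ are near, because $|\bar X_i-\bar X_j|<5\ep$ for them. The $|\cdot|_N$ norm of this contribution is thus at most $CS+C\ka^2\ep^2|d|_N$.

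\emph{Far pairs.} As $|y|\le\ep$ and $d_j\le\ep$, Lemma~\ref{lem:second} applies. The far pairs contribute at most
\[
C\ka^2\ep\Big(\frac1N\sum_{j\ \rm far}\frac{d_j}{r_{ij}^2}+\frac1N\sum_jA_{ij}(t)\Big),
\]
where
\[
A_{ij}(t)=\int\!\!\int_0^1\!\!\int a_j\big(\tau^j_s(t,X_i(t)-\lambda y)\big)\,|\nu|(\mathrm ds)\dd\lambda\,\eta(y)\dd y ,
\]
and $\tau_s^j$ is the time $\tau_s$ of the world-line $Z_j$.

The matrix $N^{-1}r_{ij}^{-2}\mathbf 1_{\rm far}$ has bounded row sums by \eqref{sum}. Its column sums are bounded too, since for far pairs $r_{ij}$ is comparable to $\min\{1,|\bar X_i-\bar X_j|\}\ge\ell$. By Schur's test, the first sum has norm at most $C|d|_N$.

For the second sum, fix $y,\lambda,s$. With $x=X_i(t)-\lambda y$, the function \eqref{psi} increases in $t$ with slope at least $1-\sup|V_i|\ge c$, and its slope in $\tau$ is between $-2$ and $-c$. Hence $t\mapsto\tau_s^j(t,X_i(t)-\lambda y)$ is increasing and bi-Lipschitz. Its value is at most $t$, and $a_j$ vanishes at negative times. A change of variables and Jensen's inequality give $\int_0^tA_{ij}^2\le C\int_0^ta_j^2$. Therefore
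\[
\int_0^t\frac1N\sum_i\Big(\frac1N\sum_jA_{ij}\Big)^2\dd t'\le C\cD(t)^2 .
\]
The lemma follows, since $\ka^2\ep=\ep_0$ and $|d(t')|_N\le C\cD(t)$ for $t'\le t$.
\end{proof}

\subsection{Convergence and uniqueness of the particle dynamics}

\begin{theorem}\label{th:mf}
Assume Hypothesis~\ref{H1} and \eqref{regime}. On the event $\mathcal E$, every solution of \eqref{Nbody} satisfies
\begin{equation}\label{mf}
|d(T)|_N\le CS,\qquad
\max_i\big(d_i(T)+\|a_i\|_{L^\infty(0,T)}\big)+\sup_{[0,T]\times\cB}|F_N-F^\ka|\le C\ka^2S .
\end{equation}
In particular, for fixed $\ka$ and any $T$, all these quantities are $O(N^{-1/2}(\log N)^2)$.
\end{theorem}
\begin{proof}
Square \eqref{ai}, average over $i$, and integrate in time. Lemmas~\ref{lem:low} and~\ref{lem:high} give, for $t\le T'$,
\[
\cD(t)^2\le CS^2+C\int_0^t\cD(\tau)^2\dd\tau+C\ep_0^2\,\cD(t)^2 .
\]
Choose $\ep_0$ so that $C\ep_0^2\le1/2$. By Gronwall's lemma, $\cD(T')\le CS$, and so $|d(T')|_N\le CS$.

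Then \eqref{Gsup} gives $|G|\le C\ka^2S$. Inserting this in \eqref{ai} and using Gronwall's lemma again, we get $d_i+a_i\le C\ka^2S$ on $[0,T']$. By \eqref{scales}, this is less than $\ep/2$ for large $N$. As the $d_i$ are continuous, $T'=T$. The bound on the field follows from \eqref{lln}.
\end{proof}

\begin{proposition}\label{pr:unique}
Under the same assumptions, with probability at least $1-CN^{-2/3}$, the event $\mathcal E$ holds and no solution has a coincidence in $[0,T]$.
\end{proposition}
\begin{proof}
We work on $\mathcal E$. Suppose that $Z_i(t_0)=Z_j(t_0)$ with $i\ne j$, and put $w(t)=|Z_i(t)-Z_j(t)|$. The flow of $F^\ka$ is bi-Lipschitz, so \eqref{mf} gives $w\le C\ka^2S$ on $[0,T]$. Choose $h=C\ka^2S+\ell$ larger than $w$ and all the $d_k$.

We compare $\delta K_k$ at $X_i(t)$ and at $X_j(t)$. By \eqref{count}, at most $CNh^3$ indices satisfy $|X_i-\bar X_k|<4h$, and for them we use the bound $C\ka^2$. For the other indices, Lemma~\ref{lem:second} and \eqref{mf} bound the difference by $C\ka^4S\,w/r_{ik}^2$. By \eqref{sum} and \eqref{scales},
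\[
|G(t,X_i)-G(t,X_j)|\le C\ka^4S\,w+C\ka^2h^3\le C(w+S),
\]
where we used $\ka^2(\ka^2S)^3=(\ka^4S)^2S$. With \eqref{regime} and \eqref{lln}, this gives $|\dot w|\le C(w+S)$. Since $w(t_0)=0$, we conclude that $|z_i-z_j|\le CS$.

As $f_0$ is bounded, the probability that some pair satisfies this inequality is at most $CN^2S^6=C\ka^3(\log N)^{12}/N\le CN^{-2/3}$.
\end{proof}

We can now put the two limits together. Let $W_1$ be the Wasserstein distance, and let $f_N(t)=N^{-1}\sum_i\delta_{Z_i(t)}$ be the empirical measure.

\begin{theorem}\label{th:main}
Assume Hypotheses~\ref{H1} and~\ref{H2}, and let $0<\theta<1/9$. There are constants $C$ and $N_0$ with the following property. Let $N\ge N_0$ and $1\le\ka\le N^\theta$, and let $z_1,\dots,z_N$ be independent with law $f_0$. Then, with probability at least $1-CN^{-2/3}$, the system \eqref{Nbody} has exactly one solution on $[0,T]$, this solution has finitely many collision times, and
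\begin{gather*}
\max_i\sup_{t\le T}|Z_i(t)-Z^\infty(t;z_i)|+\sup_{[0,T]\times\cB}|F_N-F^\infty|\le C\ka^{-2},\\
\sup_{t\le T}W_1\big(f_N(t),f^\infty(t)\big)\le C\ka^{-2}+C\,W_1\big(f_N(0),f_0\big).
\end{gather*}
\end{theorem}
\begin{proof}
By Theorem~\ref{th:kappa}, \eqref{regime} holds with $\Lambda$ independent of $\ka$. Theorem~\ref{th:N} and Proposition~\ref{pr:unique} give the first two assertions.

Theorem~\ref{th:kappa} and Gronwall's lemma show that $|\bar Z_i-Z^\infty(\cdot\,;z_i)|\le C\ka^{-2}$. Moreover $\ka^2S\le\ka^{-2}$ by \eqref{scales}. So \eqref{mf} gives the first estimate. The second follows from the first, since the Lipschitz map $Z^\infty(t;\cdot)$ transports $f_0$ to $f^\infty(t)$.
\end{proof}

By the law of large numbers, $W_1(f_N(0),f_0)\to0$ in probability. Thus the empirical measure converges to the Vlasov--Maxwell solution whenever $\ka\to\infty$ with $\ka\le N^\theta$. The trajectories $Z^\infty(\cdot\,;z_i)$ are independent, so chaos propagates as well.

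We close with two comments. First, the estimates of Theorem~\ref{th:mf} use the self-field only through its size, so they do not depend on the precise self-force formula. For the same reason, they say nothing about the finite-$N$ radiation-reaction corrections also proposed in \cite{EK}. Second, the exponent $1/9$ comes from the condition $\ka^4S\to0$, and we do not expect it to be optimal. In our range, $\ka^{-1}$ remains larger than the typical distance $N^{-1/3}$ between neighbouring particles.

\appendix
\section{The Duhamel formulae in Fourier variables}

Let $\mu\in\{0,\ka\}$ and $\omega=\sqrt{|\xi|^2+\mu^2}$. The retarded fundamental solution of $\Box+\mu^2$ has spatial Fourier transform $\mathbf 1_{t>0}\sin(t\omega)/\omega$. Let $(\Phi,A)$ be its convolution with $(1,V(t))\delta_{X(t)}$, and set
\[
U_\mu[Z]=(-\nabla\Phi-\partial_tA,\ \operatorname{curl}A).
\]
Then $K=U_0-U_\ka$. With $v=v(p)$, define
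\[
c_\pm(\xi,p)=\frac12\Big(\mp\frac\xi\omega-v,\ \pm\frac{\xi\times v}\omega\Big),\qquad
b_\pm(\xi,p)=\frac{i\,c_\pm(\xi,p)}{\pm\omega+\xi\cdot v}.
\]
For bounded $p$, the denominator has modulus at least $(1-|v|)\omega\ge c\,\omega$. Hence, uniformly in $\mu$,
\begin{equation}\label{cb}
|\partial_p^\alpha c_\pm|\le C_\alpha,\qquad |\partial_p^\alpha b_\pm|\le\frac{C_\alpha}\omega,\qquad
b_++b_-=\frac{i\,(v(\xi\cdot v)-\xi,\ \xi\times v)}{\omega^2-(\xi\cdot v)^2}.
\end{equation}

If $Z=\bar Z$ for $t\le0$, Duhamel's formula gives
\begin{multline}\label{A1}
\big(\widehat{U_\mu[Z]}-\widehat{U_\mu[\bar Z]}\big)(t,\xi)\\
=\sum_\pm\int_0^t\e^{\pm i(t-\tau)\omega}\big(c_\pm(\xi,P)\e^{-i\xi\cdot X}-c_\pm(\xi,\bar P)\e^{-i\xi\cdot\bar X}\big)\dd\tau .
\end{multline}

For a uniform motion, the potentials are boosted Coulomb or Yukawa potentials, with transform $(1,V)\e^{-i\xi\cdot X(t)}/(\omega^2-(\xi\cdot V)^2)$. By \eqref{cb}, the field then has transform $(b_++b_-)\e^{-i\xi\cdot X(t)}$.

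Take for $\bar Z$ in \eqref{A1} the uniform motion which continues the past of $Z$. We integrate by parts, using
\[
c_\pm\,\e^{\pm i(t-\tau)\omega-i\xi\cdot X(\tau)}=b_\pm\,\partial_\tau\,\e^{\pm i(t-\tau)\omega-i\xi\cdot X(\tau)} .
\]
This is the Fourier form of the division used in \cite{CL}. The boundary terms at $\tau=0$ cancel. We obtain the familiar splitting into a co-moving field and a radiation field (cf.~\cite{Sp}):
\begin{multline}\label{A2}
\widehat{U_\mu[Z]}(t,\xi)=\sum_\pm\Big\{b_\pm(\xi,P(t))\,\e^{-i\xi\cdot X(t)}\\
-\int_0^t\e^{\pm i(t-\tau)\omega}\,\dot P\cdot\nabla_pb_\pm(\xi,P)\,\e^{-i\xi\cdot X}\dd\tau\Big\}.
\end{multline}

Finally, let $f$ be transported by the characteristics of a field $F$. Integrating \eqref{A2} against $f_0$ gives
\begin{multline}\label{A3}
\int\widehat{U_\mu[Z(\cdot\,;z)]}(t,\xi)\,f_0(z)\dd z=\sum_\pm\int\Big\{b_\pm(\xi,p)\,\widehat f(t,\xi,p)\\
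-\int_0^t\e^{\pm i(t-\tau)\omega}\,\widehat{L(F,p)f}(\tau,\xi,p)\cdot\nabla_pb_\pm(\xi,p)\dd\tau\Big\}\dd p .
\end{multline}

\end{document}
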